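\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\Hp}{{H^1_k}}
\newcommand{\Hm}{{H^{-1}_k}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
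\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title[Nonlinear stability of non-monotonic shear flows]{Nonlinear Asymptotic Stability of Non-monotonic Shear Flows at the Threshold $\nu^{1/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth, spectrally stable shear flow with two non-degenerate critical points on the rectangular torus is nonlinearly stable for the 2d Navier--Stokes equations under Sobolev perturbations of size $c\nu^{1/3}$. The perturbation undergoes inviscid damping and vorticity depletion, and the solution relaxes to a shear flow on the time scale $\nu^{-1/3}$. The estimates hold for as long as the laminar profile stays spectrally stable, and for all time if a force keeps it steady. Among non-monotonic flows this threshold was known only for the Kolmogorov flow. We replace the special structure of that flow by two local positive commutator estimates.
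\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We study the Navier--Stokes equations on the rectangular torus $\T_{2\pi\kappa}\times\T$, $\kappa<1$:
\begin{equation}\label{NS}
\p_t\mathbf v+\mathbf v\cdot\nabla\mathbf v+\nabla p=\nu\Delta\mathbf v+\nu(\mathfrak f(y),0),\qquad \nabla\cdot\mathbf v=0.
\end{equation}
The viscosity $\nu$ is small, and $\mathfrak f$ is a fixed smooth function with mean zero, which may vanish. Simulations show that such flows can organize into shear flows long before the viscous time $\nu^{-1}$, see \cite{YMC03,BW13}. To explain this, one would like to know which shear flows rapidly attract their neighbors, and how large a perturbation they tolerate as $\nu\to0$.

A periodic shear flow has critical points, and these slow the enhanced dissipation rate from $\nu^{1/3}$ to $\nu^{1/2}$. Chen, Jia, Wei and Zhang \cite{CJWZ25} showed that the Kolmogorov flow $(\cos y,0)$ nevertheless tolerates Sobolev perturbations of size $\nu^{1/3}$, just as the Couette flow does. The reason is vorticity depletion, which empties the region where dissipation is slow. Their proof uses algebraic identities of the cosine profile. Beekie, Chen and Jia \cite{BCJ26} then proved that the optimal depletion and damping rates for the \emph{linearized Euler} equations hold for general spectrally stable profiles. This left open whether the Kolmogorov flow is exceptional at the nonlinear level.

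We show that it is not. The threshold $\nu^{1/3}$ holds, with no logarithmic loss, for every smooth profile in the class of \cite{BCJ26}. No symmetry, Arnold-type sign condition, or closeness to a known flow is needed.

\subsection{Main equations}
Given a profile $b(y)$, let $B(\sigma,y)$ solve
\[
\p_\sigma B=\p_y^2B+\mathfrak f,\qquad B(0)=b,
\]
so that $(B(\nu t,y),0)$ solves \eqref{NS}. Take $\mathbf v(0)=(b,0)+u_{\rm in}$, where $u_{\rm in}=\nabla^\perp\Delta^{-1}\omega_{\rm in}$, $\nabla^\perp=(-\p_y,\p_x)$, and $\omega_{\rm in}$ has mean zero. Let $P_0$ be the average in $x$ and $P_{\neq}=I-P_0$. We put the shear part of the data into the background by setting
\begin{equation}\label{defU}
U(t,y):=B(\nu t,y)+e^{\nu t\p_y^2}P_0u^x_{\rm in},\qquad \mathbf v=(U,0)+u.
\end{equation}
The solution is global, and the vorticity $\omega$ of $u$ satisfies
\begin{equation}\label{main}
\begin{gathered}
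\p_t\omega+\cL_U\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,\qquad\omega(0)=P_{\neq}\omega_{\rm in},\\
\cL_U:=U\p_x-U''\p_x\Delta^{-1}-\nu\Delta.
\end{gathered}
\end{equation}

\subsection{Main results}
We call a profile \emph{admissible} if it satisfies the following conditions. They are those of \cite{BCJ26}, for smooth profiles.

\begin{assumption}\label{ass}
\leavevmode
\begin{itemize}
\item The function $b\in C^\infty(\T)$ has exactly two critical points, and $b''\neq0$ at both.
\item For each $k\in\kappa^{-1}\Z\setminus\{0\}$, the operator $L_k:=b-b''(\p_y^2-k^2)^{-1}$ on $L^2(\T)$ has no eigenvalue and no generalized embedded eigenvalue (Definition \ref{def:emb}).
\end{itemize}
\end{assumption}

\begin{remark}\label{rem:adm}
Admissibility is an open condition. Moreover, every profile satisfying the first condition is admissible once $\kappa$ is small enough. Both facts are proved in Section \ref{sec:adm}.
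\end{remark}

\begin{theorem}\label{thm1}
Let $S\in(0,\infty]$ be such that the closure of $\{B(\sigma):0\le\sigma<S\}$ in $C^\infty(\T)$ consists of admissible profiles. There are $\nu_0,c_0,c>0$ such that, if $0<\nu\le\nu_0$ and
\begin{equation}\label{small}
\|\omega_{\rm in}\|_{H^6}\le c_0\nu^{1/3},
\end{equation}
then the following hold for $0\le t<S/\nu$, with $\ep:=\|P_{\neq}\omega_{\rm in}\|_{H^6}$. All constants depend only on $b,\mathfrak f,\kappa,S$.

(i) Relaxation to a shear flow:
\[
\|P_{\neq}\omega(t)\|_{L^2}\lesssim\ep\big(\la\nu t^3\ra^{-5/4}+\nu^{1/3}\big)e^{-c\nu^{1/2}t},\qquad\|P_0\omega(t)\|_{L^2}\lesssim\ep\nu^{1/3}.
\]

(ii) Inviscid damping:
\[
\|P_{\neq}u^x(t)\|_{L^2}\lesssim\ep\big(\jt^{-1}+\nu^{1/3}\big)e^{-c\nu^{1/2}t},\qquad
\|u^y(t)\|_{L^2}\lesssim\ep\big(\jt^{-2}+\nu^{1/3}\big)e^{-c\nu^{1/2}t}.
\]

(iii) Vorticity depletion: for $t\le\nu^{-1/2}$ we have $\omega=\omega^a+w$, where
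\[
|\omega^a(t,x,y)|\lesssim\ep\big(|b'(y)|^2+\jt^{-1}\big)e^{-\nu|b'(y)|^2t^3/3},\qquad\|w(t)\|_{L^2}\lesssim\ep\nu^{1/3}.
\]
\end{theorem}

By Remark \ref{rem:adm}, the theorem applies with some $S>0$ to every admissible $b$ and every $\mathfrak f$. If $\mathfrak f=-b''$, then $(b,0)$ is a steady state, we can take $S=\infty$, and the solution converges to $(b,0)$. Without a force we have the following global statement.

\begin{theorem}\label{thm2}
Suppose that $\mathfrak f=0$, that $b$ has mean zero, and that $e^{\sigma\p_y^2}b$ is admissible for all $\sigma\ge0$. If $\nu$ and $c_0$ are small enough, then \eqref{small} also implies
\[
\|\omega(t)\|_{L^2}\lesssim\ep\nu^{1/3}e^{-\nu t}\qquad\text{for all }t\ge\nu^{-1}.
\]
\end{theorem}

\begin{remark}
For $b=\cos y$, bounds of the form (i) and (ii) were proved in \cite{CJWZ25} for $H^3$ data. We have not tried to lower our regularity $H^6$. As in \cite{CJWZ25}, the word threshold refers to stability: we do not prove instability for larger data.
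\end{remark}

\subsection{Main Ideas and Outline}
We use the quasilinear scheme of Wei and Zhang \cite{WZ}, in the form given to it in \cite{CJWZ25}. An approximate solution $\omega^a$ is obtained by multiplying the linearized Euler solution by $e^{-\nu k^2|b'|^2t^3/3}$ and a phase. The remainder $w$ should have size $\nu^{2/3}$ in $L^2$, and is estimated on three time intervals. The results of \cite{BCJ26} control $\omega^a$, see Sections \ref{sec:spec} and \ref{sec:app}. To control $w$ for a general profile we must solve three problems.

The first is a sharp resolvent estimate, uniform in $\nu$, $k$ and the profile. Near a critical point, $L_k$ is modeled on $v^2-2(\p_v^2-k^2)^{-1}$, which has a positive commutator with a bounded function of the generator of dilations. This was observed by N.~Zhang \cite{Z26} for the Poiseuille flow. Away from the critical points we use a Fourier multiplier in the variable $b(y)$. Together the two multipliers of Section \ref{sec:mult} give the resolvent estimate up to a compact term, without any splitting of the spectral parameter. In Section \ref{sec:lap} we remove the compact term by testing against an Airy integral, which links the viscous equation to Assumption \ref{ass}.

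The second problem is the motion of the background. The mode $k$ decays in time $(\nu|k|)^{-1/2}$. During that time $kU$ changes by $(\nu|k|)^{1/2}$, which equals the decay rate, so freezing the coefficients fails. In Section \ref{sec:lin} we cancel the change of $U$ at both critical points by a Galilean transformation and a change of time. What remains is absorbed by the faster dissipation away from these points.

The third problem is the reaction term $t\,b'\,\p_x\Delta^{-1}w\,\p_x\omega^a$, which produces echoes. We pair it with a solution $z$ of the adjoint equation. This calls for bounds on $e^{iltb}z_k$ in $L^2_tH^{-1}$, for $l\ne k$. Lemma \ref{lem:avg} gives them on each region $|b'|\approx r$, using only the transport part of the equation. The echoes lose a factor $r^{-3/2}$, and slow dissipation loses $r^{-2/3}$. The factor $b'$ and quadratic depletion gain $r^3$. The sum over dyadic $r$ therefore converges, and Section \ref{sec:proof} closes the argument.

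\subsection{Related results and comparison with existing literature}
For the Couette flow, Bedrossian, Vicol and Wang \cite{BVW18} obtained the Sobolev exponent $1/2$. Masmoudi and Zhao \cite{MZ22} lowered it to $1/3$, see also \cite{WZ23,WZ}. Beekie and He \cite{BH24} treated spectrally stable monotone flows. Multipliers of arctangent type, as in Section \ref{sec:nd}, are a standard tool in this literature. Li and Zhao \cite{LZ} showed that diffusion can make a stable monotone profile unstable. This is why our hypotheses involve $B(\sigma)$ and not just $b$.

Vorticity depletion for shear flows was predicted by Bouchet and Morita \cite{BM10}, and proved in \cite{WZZ19,WZZ20,IIJ24,BCJ26}. We take from \cite{WZZ19,IIJ24} the idea of proving a limiting absorption principle by contradiction. For the linearized Navier--Stokes equations around a fixed admissible profile, \cite{BCJ24} gives enhanced dissipation and almost sharp depletion for $H^3$ data. We need instead estimates with no loss of derivatives, for $L^2$ data and a moving profile.

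Earlier nonlinear results for non-monotonic flows concern special profiles, as far as we know. For the Kolmogorov flow, the exponent $\frac23+$ of \cite{WZZ20} was lowered to $1/3$ in \cite{CJWZ25}. Our space $X$ is a simplified version of the space used there. For the Poiseuille flow on $\T\times\R$, the exponent has gone from $\frac34+$ in \cite{CEW20} to $5/8$ in \cite{Z26}. The exponent $2/3$ is known for a class of symmetric flows in a channel with no-slip walls \cite{CLSZ25}.

\subsection{Notation}
\begin{itemize}
\item \textit{Sobolev spaces}: We write $g_k(y)$, $k\in\kappa^{-1}\Z$, for the Fourier modes in $x$. Thus $|k|>1$ if $k\neq0$. The symbols $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2$. We set $\Delta_k=\p_y^2-k^2$ and $\|g\|_{H^s_k}=\|(-\Delta_k)^{s/2}g\|$. In this norm $k^2$ is replaced by $1$ when $k=0$.

\item \textit{Dissipation norm}: Let
\[
\|g\|_{Y_k}^2:=\nu\|g\|_\Hp^2+|k|\|g\|_\Hm^2,\qquad\gamma_k:=(\nu|k|)^{1/2}+\nu k^2,
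\]
and let $Y_k^*$ be the dual norm. Since $\|g\|^2\le\|g\|_\Hp\|g\|_\Hm$, for $k\ne0$ we have
\begin{equation}\label{Y}
\begin{gathered}
\gamma_k^{1/2}\|g\|\lesssim\|g\|_{Y_k},\qquad \gamma_k\ge\max\big(\nu^{2/3}|k|,\ \nu^{7/9}|k|^{4/3}\big),\\
\|g\|_{Y_k^*}\lesssim\min\big(\nu^{-1/2}\|g\|_\Hm,\ \gamma_k^{-1/2}\|g\|,\ |k|^{-1/2}\|g\|_\Hp\big).
\end{gathered}
\end{equation}

\item \textit{Space-time norms}: On a time interval $J$, and for a given background $U$, let
\[
X_k:=L^\infty L^2\cap L^2Y_k,\qquad X_k':=L^1L^2+L^2Y_k^*,
\]
\[
\|z\|_{Z_k}:=\|z\|_{X_k}+\|(\p_t+ikU)z\|_{X'_k},\qquad\|F\|_{Z_k^*}:=\sup_{\|z\|_{Z_k}\le1}\Big|\int_J\la F,z\ra\,dt\Big|.
\]
For functions of $(t,x,y)$, the norms $X,X',Z,Z^*$ are the $\ell^2$ sums over $k$. In particular $\|g\|_{L^\infty L^2}\lesssim\|g\|_X$ and $\|F\|_{Z^*}\lesssim\|F\|_{X'}\lesssim\|F\|_{L^1L^2}$.

\item \textit{Families of profiles}: $\K$ is a set of admissible profiles which is compact in $C^5$, and $\K_{\delta_0}$ is its $\delta_0$-neighborhood in $C^5(\T;\R)$. For small $\delta_0$, each $b\in\K_{\delta_0}$ has exactly two critical points, and $|b'|+|b''|\gtrsim1$ and $\max b-\min b\gtrsim1$ uniformly.

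\item \textit{Good derivative}: $\Gamma:=\p_y+tb'(y)\p_x$. On the mode $k$ it acts as $e^{-iktb}\p_ye^{iktb}$.
\end{itemize}

\section{Spectral property and inviscid estimates}\label{sec:spec}
We use the following notion from \cite{WZZ19,BCJ26}.

\begin{definition}\label{def:emb}
A number $\lambda\in b(\T)$ is a generalized embedded eigenvalue of $L_k$ if it is an eigenvalue, or if it is a regular value of $b$ and some nonzero $\psi\in H^1(\T)$ solves
\begin{equation}\label{emb}
\Delta_k\psi={\rm P.V.}\frac{b''\psi}{b-\lambda}+i\pi\sum_{b(z)=\lambda}\frac{b''(z)\psi(z)}{|b'(z)|}\,\delta(y-z).
\end{equation}
\end{definition}

The next theorem is contained in \cite[Theorem 1.4]{BCJ26}, with the free parameter there equal to $1/4$. It is the only nonstandard result that we quote in proving Theorem \ref{thm1}.

\begin{theorem}[Beekie, Chen, Jia]\label{thm:BCJ}
Let $b$ be admissible and $k\neq0$. Let $\p_t\omega^E_k+ikL_k\omega^E_k=0$, and set
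\[
\psi_k^E=\Delta_k^{-1}\omega_k^E,\qquad f_k=e^{iktb}\omega^E_k,\qquad\ep_k=|k|^{-3/4}\|\omega_k^E(0)\|_{H^4_k}.
\]
Then, uniformly in $k$, $t\ge0$ and $y\in\T$,
\begin{gather}
k^2|\psi^E_k|\lesssim\ep_k\jt^{-2},\qquad|\Gamma\psi_k^E|\lesssim\ep_k\jt^{-3/2},\label{Epsi}\\
|f_k|\lesssim\ep_k\big(|b'|^2+\jt^{-1}\big),\qquad|f_k'|\lesssim\ep_k\big(|b'|+\jt^{-1/2}\big),\qquad\|f_k''\|\lesssim\ep_k.\label{Ef}
\end{gather}
\end{theorem}

\section{Bounds on two multipliers}\label{sec:mult}

\subsection{The non-degenerate case}\label{sec:nd}
Let $b\in\K_{\delta_0}$ and $0<r\le1$. Let $I$ be an interval of length $O(r)$ on which $|b'|\approx r$. Let $\chi\in C_c^\infty(I)$ be real, with $|\chi|+r|\chi'|\lesssim1$. For $N>0$ and $\xi\in\R$ define
\[
\cT z(\eta):=\int_\T\chi z\,e^{-i\eta b/r}dy,\qquad[z]_{N,\xi}^2:=\int_\R\frac{|\cT z(\eta)|^2\,d\eta}{N^2+(\eta+\xi)^2},\qquad M_{N,\xi}:=\cT^*\arctan\Big(\frac{\eta+\xi}N\Big)\cT .
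\]

\begin{lemma}\label{lem:M}
The self-adjoint operator $M=M_{N,\xi}$ satisfies
\begin{gather}
\|Mz\|\lesssim\|z\|,\qquad\|(Mz)'\|\lesssim\|z'\|+r^{-1}\|z\|,\label{Mbd}\\
\p_\xi\la Mz,z\ra=N[z]_{N,\xi}^2,\qquad2\Re\la ibz,Mz\ra=rN[z]^2_{N,\xi}.\label{Mid}
\end{gather}
Moreover
\begin{gather}
\|\chi z\|^2\lesssim N^2[z]_{N,0}^2+N^{-2}\big(\|z'\|^2+r^{-2}\|z\|^2_{L^2(I)}\big),\label{Mint}\\
\Big|\int_\T\chi^2e^{-i\xi b/r}g\bar z\,dy\Big|\lesssim\big(\|g'\|_{L^2(I)}+N\|g\|_{L^2(I)}\big)[z]_{N,\xi}\qquad\text{if }N\ge r^{-1}.\label{Mpair}
\end{gather}
\end{lemma}

\begin{proof}
The coordinate $v=b(y)/r$ satisfies $|v'|\approx1$ and $|v''|\lesssim r^{-1}$ on $I$. Since $\cT z$ is the Fourier transform of $\chi z/|v'|$ in $v$, we have
\[
\|\cT z\|\approx\|\chi z\|,\qquad\|\eta\cT z\|\lesssim\|z'\|_{L^2(I)}+r^{-1}\|z\|_{L^2(I)},\qquad\|(\cT^*\zeta)'\|\lesssim\|\eta\zeta\|+r^{-1}\|\zeta\|.
\]
This gives \eqref{Mbd}. It also gives \eqref{Mint}, because $1\le N^2/(N^2+\eta^2)+\eta^2/N^2$. The first identity in \eqref{Mid} is immediate. The second follows from $\cT(ibz)=-r\p_\eta\cT z$ and an integration by parts. Finally, the integral in \eqref{Mpair} equals $\frac1{2\pi}\int\cT(|v'|g)(\eta+\xi)\overline{\cT z(\eta)}\,d\eta$, and we apply Cauchy--Schwarz.
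\end{proof}

The function $|b'|$ is comparable to the distance to the critical points. We can therefore fix triples $(\chi_\alpha,I_\alpha,r_\alpha)$ as above such that $\sum_\alpha\chi_\alpha^2=1$ away from the critical points, the $r_\alpha$ are dyadic, and each dyadic value occurs a bounded number of times.

\begin{lemma}\label{lem:avg}
Let $U=b+\p_t\theta$, with $\theta\in C^1(J;C^2(\T))$ real. Suppose that $\|\theta'(t)\|_{L^\infty}\lesssim\tau(t)$, where $\tau\ge1$ is $C^1$ and nondecreasing. Then for all $k,l$ and $N>0$,
\begin{equation}\label{avg}
|k-l|\,rN\int_J\frac{[e^{ik\theta}z]^2_{N,lrt}}{\tau+r^{-1}}\,dt\lesssim\|z\|_{Z_k}^2 .
\end{equation}
If $k\ne0$, then also
\begin{equation}\label{wed}
\|\tau^{-1}b'z\|_{L^2L^2}\lesssim(\nu k^2)^{-1/6}\|z\|_{Z_k}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\Theta=\tau+r^{-1}$, $\tilde z=e^{ik\theta}z$, $G=(\p_t+ikU)z$, and $M(t)=e^{-ik\theta}M_{N,lrt}e^{ik\theta}$. By \eqref{Mbd}, $M(t)$ has norm $O(1)$ on $L^2$ and $O(\Theta)$ on $\Hp$. Being self-adjoint, it has norm $O(\Theta)$ on $\Hm$, and hence on $Y_k$. Since $(\p_t+ikb)\tilde z=e^{ik\theta}G$, the identities \eqref{Mid} give
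\[
\frac d{dt}\la M(t)z,z\ra=(l-k)\,rN[\tilde z]^2_{N,lrt}+2\Re\la G,M(t)z\ra .
\]
Divide by $\Theta$ and integrate. As $\Theta^{-1}\le1$ is monotone, the left side contributes $O(\|z\|^2_{L^\infty L^2})$. The last term contributes $O(\|G\|_{X_k'}\|z\|_{X_k})$. This proves \eqref{avg}.

Now take $l=0$ and $N=(|k|r/\nu)^{1/3}$. We have $\Theta\le2\tau/r$. Since $|I|\lesssim r$ and $\|z\|_{L^\infty}\lesssim\|z\|_\Hp$, we also have
\[
\|\tilde z'\|^2+r^{-2}\|\tilde z\|^2_{L^2(I)}\lesssim\tau^2r^{-1}\|z\|_\Hp^2 .
\]
Hence \eqref{Mint} and \eqref{avg} yield
\[
\int_J\tau^{-2}\|\chi z\|^2dt\lesssim\frac1r\Big(\frac N{|k|r}+\frac1{\nu N^2}\Big)\|z\|_{Z_k}^2=2r^{-5/3}(\nu k^2)^{-1/3}\|z\|^2_{Z_k}.
\]
Apply this to each $\chi_\alpha$, multiply by $r_\alpha^2$, and sum.
\end{proof}

\subsection{The degenerate case}
The following is a variant of the multiplier in \cite{Z26}. We choose its kernel so that the commutator can be computed exactly.

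\begin{lemma}\label{lem:dil}
There is a self-adjoint operator $\cM$ on $L^2(\R_v)$, bounded on $L^2(\R)$ and on $H_k^{\pm1}(\R)$ uniformly in $k\neq0$, with the following property. If $W\in H^1(\R)$ has compact support and $\Psi=(\p_v^2-k^2)^{-1}W$, then
\begin{equation}\label{dil}
\|\Psi\|_\Hp^2\lesssim-\Re\la i(v^2W-2\Psi),\cM W\ra .
\end{equation}
\end{lemma}

\begin{proof}
Let $D_sg(v)=e^{s/2}g(e^sv)$, so that $D_s=e^{isA}$ with $A=-i(v\p_v+\frac12)$. Set
\[
\cM:=i\,{\rm P.V.}\!\int_\R\frac{e^{-|s|}}{2\sinh s}D_s\,ds,\qquad Q:=\int_\R e^{-|s|}D_s\,ds=2(1+A^2)^{-1}.
\]
The kernel of $\cM$ is odd, so $\cM$ is symmetric. This kernel and its product with $e^s$ both differ from $(2s)^{-1}\mathbf 1_{|s|<1}$ by integrable functions. The operator ${\rm P.V.}\int_{-1}^1D_s\,ds/s$ is bounded, by the spectral theorem and the boundedness of the sine integral. Since $\p_vD_s=e^sD_s\p_v$, we get $\|\cM g\|\lesssim\|g\|$ and $\|(\cM g)'\|\lesssim\|g'\|$. The bound on $\Hm$ follows by duality.

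Let $H=v^2W-2\Psi$. The relations $D_sv=e^svD_s$ and $\p_vD_s=e^sD_s\p_v$ give
\[
\la D_sH,W\ra-\la D_sW,H\ra=2\sinh s\,\big(\la D_s(vW),vW\ra+2\la D_s\Psi',\Psi'\ra\big).
\]
Integrating in $s$, we find
\[
-2\Re\la iH,\cM W\ra=\la Q(vW),vW\ra+2\la Q\Psi',\Psi'\ra=:\mathfrak q^2 .
\]
By the formula for $Q$,
\begin{equation}\label{test}
|\la vW,\varphi\ra|+|\la\Psi',\varphi\ra|\lesssim\mathfrak q\,\big(\|\varphi\|+\|v\varphi'\|\big)\qquad\text{for }\varphi\in D(A).
\end{equation}
It remains to show $\|\Psi\|_\Hp\lesssim\mathfrak q$. Since $Q$ commutes with dilations, we may take $k=1$. Write $\Psi=\Psi_0+\Psi(0)e^{-|v|}$. The two terms are orthogonal in $H^1$. For $\varphi=\Psi_0/v$, Hardy's inequality gives $\|\varphi\|+\|v\varphi'\|\lesssim\|\Psi_0'\|$, while $\la vW,\varphi\ra=-\|\Psi_0\|_{H^1}^2$. So $\|\Psi_0\|_{H^1}\lesssim\mathfrak q$ by \eqref{test}. For $\varphi={\rm sgn}(v)e^{-|v|}\in D(A)$ we have $\la\Psi',\varphi\ra=\la\Psi_0',\varphi\ra-\Psi(0)$. So $|\Psi(0)|\lesssim\mathfrak q$ as well.
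\end{proof}

\section{The Limiting Absorption Principle with viscosity}\label{sec:lap}

\begin{proposition}\label{prop:lap}
Given $\K$, there are $\delta_0,\nu_0>0$ such that for $b\in\K_{\delta_0}$, $0<\nu\le\nu_0$, $k\ne0$, $\Re\mu\ge0$ and $w\in H^1(\T)$,
\begin{equation}\label{lap}
\|w\|_{Y_k}\lesssim\|(\mu+ikL_k-\nu\Delta_k)w\|_{Y_k^*}.
\end{equation}
\end{proposition}

By complex conjugation we may assume $k>0$. Put $h=\nu/k$ and $\mu=-ik\lambda$, so that $\Im\lambda\ge0$. Let $\psi=\Delta_k^{-1}w$ and
\begin{equation}\label{OS}
f:=i(b-\lambda)w-ib''\psi-h\Delta_kw,\qquad\tn w^2:=h\|w\|_\Hp^2+\|\psi\|_\Hp^2 .
\end{equation}
If $\tn\cdot_*$ denotes the dual norm, then \eqref{lap} reads $\tn w\lesssim\tn f_*$.

\subsection{The estimate up to a compact term}

\begin{lemma}\label{lem:gard}
We have $\tn w\lesssim\tn f_*+\|\psi\|$. This does not use the spectral condition in Assumption \ref{ass}, and the constant is independent of $k\ge1$, $h\le1$, $\lambda$ and $\kappa$.
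\end{lemma}

\begin{proof}
Let $\E=(\tn f_*+\|\psi\|)\tn w$. We must show $\tn w^2\lesssim\E$. Integration by parts gives $|\Im\la b''\psi,w\ra|=|\Im\la b'''\psi,\psi'\ra|\lesssim\E$. So the real part of $\la f,w\ra$ yields
\begin{equation}\label{en}
\Im\lambda\,\|w\|^2+h\|w\|_\Hp^2\lesssim\E .
\end{equation}
Set $g:=i(b-\Re\lambda)w-ib''\psi=f+h\Delta_kw-(\Im\lambda)w$. By \eqref{en},
\begin{equation}\label{gM}
|\la g,Mw\ra|\lesssim\E\qquad\text{for any }M\text{ with norm $O(1)$ on }L^2\text{ and }H_k^{\pm1}.
\end{equation}
Fix a small $\delta>0$ and a smooth partition of unity $1=\chi_1+\dots+\chi_4$. Here $\chi_1,\chi_2$ equal $1$ within distance $\delta$ of the two critical points and vanish beyond distance $2\delta$. Each of $\chi_3,\chi_4$ is supported in an interval where $b'\ne0$.

\textbf{Step 1: the non-degenerate region.} Let $\chi\in\{\chi_3,\chi_4\}$. We use Lemma \ref{lem:M} with $r=1$, $N\ge1$, and constants depending on $\delta$. By \eqref{Mid} and \eqref{gM},
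\[
N[w]_{N,0}^2=2\Re\la g+ib''\psi,M_{N,0}w\ra\le C_\delta\big(\E+\|\psi\|_\Hp^2\big).
\]
We have $\|\chi\psi\|_\Hp^2=\|\chi'\psi\|^2-\Re\la\chi^2\psi,w\ra$ and $\|\psi\|^2\le\E$. Hence \eqref{Mpair} gives
\begin{equation}\label{nd}
\|\chi\psi\|_\Hp^2\le C_\delta\big(N^{-1/2}\|\psi\|_\Hp^2+N^{3/2}\E\big).
\end{equation}

\textbf{Step 2: the degenerate region.} Let $\chi\in\{\chi_1,\chi_2\}$, let $y_*$ be its critical point, and let $\beta=b''(y_*)$. Choose a $C^3$ coordinate $v(y)$ with $b=b(y_*)+\beta v^2/2$ and $v'(y_*)=1$. Define $\Pi z=(\chi z)\circ v^{-1}$, extended by zero to $\R$. Both $\Pi$ and $\Pi^*$ have norm at most $C_\delta$ on $L^2$ and $\Hp$, and hence on $\Hm$. Put $W=\Pi w$ and $\Psi=(\p_v^2-k^2)^{-1}W$.

For $\varphi\in H^1(\R)$ and $\tilde\varphi=\overline{\varphi\circ v}$, integration by parts gives
\[
\la W-(\p_v^2-k^2)\Pi\psi,\varphi\ra=\int\chi\Big(\frac1{v'}-v'\Big)\psi'\tilde\varphi'\,dy+\int\psi\Big(\frac{\chi'\tilde\varphi'}{v'}+\big((\chi v')'\tilde\varphi\big)'\Big)dy .
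\]
On the support of $\chi$ we have $|v'-1|+|b''-\beta|\lesssim\delta$. Therefore
\begin{equation}\label{loc}
\|\Psi-\Pi\psi\|_\Hp+\|\beta\Psi-\Pi(b''\psi)\|_\Hp\le C\delta\|\psi\|_\Hp+C_\delta\|\psi\|,
\end{equation}
with $C$ independent of $\delta$. Next,
\[
\Pi g=i\big(b(y_*)-\Re\lambda\big)W+\frac{i\beta}2(v^2W-2\Psi)+i\big(\beta\Psi-\Pi(b''\psi)\big).
\]
Pair this with $\cM W$ and take real parts. The first term on the right drops out, and \eqref{gM} applies to $\Pi^*\cM\Pi$. By Lemma \ref{lem:dil},
\[
\|\Psi\|_\Hp^2\le C_\delta\E+C\|\beta\Psi-\Pi(b''\psi)\|_\Hp\|\Psi\|_\Hp .
\]
Together with \eqref{loc}, this gives
\begin{equation}\label{dg}
\|\chi\psi\|_\Hp^2\le C\delta^2\|\psi\|_\Hp^2+C_\delta\E .
\end{equation}
Add \eqref{nd} and \eqref{dg}, and choose first $\delta$ small and then $N$ large. We get $\|\psi\|_\Hp^2\lesssim\E$. With \eqref{en}, this proves the lemma.
\end{proof}

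\subsection{Proof of Proposition \ref{prop:lap}}
Suppose that the proposition is false. Then there are $b_n,\nu_n,k_n,\lambda_n,w_n$ with
\[
{\rm dist}_{C^5}(b_n,\K)\to0,\qquad\nu_n\to0,\qquad\tn{w_n}=1,\qquad\tn{f_n}_*\to0 .
\]
By Lemma \ref{lem:gard}, $1\lesssim\|\psi_n\|\le k_n^{-1}$. After passing to a subsequence, $k_n=k$ is fixed, $b_n\to b\in\K$, and $\psi_n\rightharpoonup\psi\ne0$ in $H^1$. Put $w=\Delta_k\psi$. Both $f_n$ and $h_n\Delta_kw_n$ tend to zero in $H^{-1}$. If $|\lambda_n|\to\infty$ along a subsequence, then \eqref{OS} forces $w=0$. So we may assume $\lambda_n\to\lambda$, and then
\begin{equation}\label{ray}
(b-\lambda)w=b''\psi
\end{equation}
in the sense of distributions. Each of the following cases contradicts the admissibility of $b$.

\emph{Case I: $\lambda\notin b(\T)$.} Then $w\in L^2$, and $\lambda$ is an eigenvalue.

\emph{Case II: $\lambda$ is a critical value.} Then $\varphi=b-\lambda$ vanishes at just one point, say $y=0$, and $|\varphi|\approx y^2$. Equation \eqref{ray} says that $(\varphi\psi'-\varphi'\psi)'=k^2\varphi\psi$. The continuous function $\varphi\psi'-\varphi'\psi$ is $y$ times an $L^2$ function, so it vanishes at $0$. Hence, for $y\neq0$,
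\[
(\psi/\varphi)'=k^2\varphi^{-2}\int_0^y\varphi\psi .
\]
Since $\psi$ is bounded, this gives $\psi=O(y^2|\log|y||)$. Using the formula again shows that $(\psi/\varphi)'$ is bounded on both sides of $0$. Thus $\psi=O(y^2)$, $\psi'=O(|y|)$ and $\psi''=O(1)$ for $y\ne0$. So $\psi\in H^2(\T)$, and $\lambda$ is an eigenvalue.

\emph{Case III: $\lambda\in b(\T)$ is a regular value.} Let $b(y_c)=\lambda$, and let $\varphi$ be smooth and supported in a small neighborhood of $y_c$. Choose $y_n\to y_c$ with $b_n(y_n)=\Re\lambda_n$. Put $a_n=h_nb_n'(y_n)^2$ and
\[
\zeta_n(v)=\int_0^\infty e^{-isv}p_n(s)\,ds,\qquad p_n(s)=e^{-s\Im\lambda_n-a_ns^3/3}.
\]
Then $(iv+\Im\lambda_n)\zeta_n-a_n\zeta_n''=1$. Since $|(s^2p_n)'|\lesssim se^{-a_ns^3/6}$, Plancherel's theorem gives
\[
\|\zeta_n\|_{H^{-1}(\R)}\lesssim1,\qquad\|\zeta_n\|_{H^1(\R)}+\|v\zeta_n''\|_{L^2(\R)}\lesssim h_n^{-1/2}.
\]
By dominated convergence, $i\zeta_n\to{\rm P.V.}\frac1v+i\pi\delta$ strongly in $H^{-1}(\R)$.

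Let $\varphi_n(y)=\varphi(y)\,\zeta_n(b_n(y)-\Re\lambda_n)$. On its support, $|b_n'(y)^2-b_n'(y_n)^2|\lesssim|b_n(y)-\Re\lambda_n|$. It follows that
\[
\tn{\varphi_n}\lesssim1,\qquad\big\|\big(i(b_n-\lambda_n)-h_n\Delta_k\big)\varphi_n-\varphi\big\|\lesssim h_n^{1/2}.
\]
Also $\|w_n\|\le h_n^{-1/4}$ by interpolation. Multiplying \eqref{OS} by $\varphi_n$ and integrating, we get
\[
\int w_n\varphi\,dy=\int b_n''\psi_n\varphi\;i\zeta_n(b_n-\Re\lambda_n)\,dy+o(1).
\]
In the variable $v=b_n(y)-\Re\lambda_n$, the functions $b_n''\psi_n\varphi/|b_n'|$ converge weakly in $H^1(\R)$. So we can pass to the limit, and \eqref{emb} holds near $y_c$. Away from the roots of $b-\lambda$ it holds by \eqref{ray}. Thus $\lambda$ is a generalized embedded eigenvalue. \qed

\subsection{Proof of Remark \ref{rem:adm}}\label{sec:adm}
Let $b$ satisfy the first condition in Assumption \ref{ass}, and suppose that \eqref{lap} holds for some $k>0$ and all small $\nu$. Letting $\nu\to0$ gives
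\[
\|w\|_\Hm\lesssim\|(L_k-\lambda)w\|_\Hp\qquad\text{for }w\in H^1,\ \Im\lambda\ge0 .
\]
Let $\lambda$ be an eigenvalue or generalized embedded eigenvalue, with stream function $\psi$. By conjugation we may assume $\Im\lambda\ge0$. As $a\downarrow0$, the functions $w_a=b''\psi/(b-\lambda-ia)$ converge to $\Delta_k\psi$ in $H^{-1}$. For an eigenvalue this is dominated convergence, and otherwise it is the Plemelj formula in $H^{-1}$. Hence $(L_k-\lambda-ia)w_a=b''(\psi-\Delta_k^{-1}w_a)\to0$ in $H^1$, which forces $\psi=0$.

So \eqref{lap} implies the spectral condition, and Proposition \ref{prop:lap} gives openness. By Lemma \ref{lem:gard} and $\|\psi\|\le k^{-1}\tn w$, the estimate \eqref{lap} holds for all $|k|\ge k_0(b)$. Thus $b$ is admissible when $\kappa\le1/k_0(b)$. \qed

\section{Bounds on the linearized Navier--Stokes flow}\label{sec:lin}

\begin{proposition}\label{prop:lin}
Let $\delta_0$ be as in Proposition \ref{prop:lap}. Suppose that on $J=[t_0,t_1]$,
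\begin{equation}\label{hypU}
U(t)\in\K_{\delta_0},\qquad\|\p_tU\|_{C^3}\le C_0\nu,
\end{equation}
and that $\nu$ is small, depending on $\K$ and $C_0$. If $w$ has mean zero and $\p_tw+\cL_Uw=F$, then for every $k$,
\begin{equation}\label{lin}
\|w_k\|_{X_k}\lesssim\|w_k(t_0)\|+\|F_k\|_{Z_k^*}.
\end{equation}
If $k\ne0$ and $w_k(t_0)=0$, then also
\begin{equation}\label{linH}
\|w_k\|_{L^\infty\Hm}\lesssim\la t_1-t_0\ra\|F_k\|_{L^1\Hm}.
\end{equation}
The constants depend only on $\K$, $C_0$ and $\kappa$.
\end{proposition}

\begin{proof}
We drop the index $k$ from $w$ and $F$, and first prove
\begin{equation}\label{lin0}
\|w\|_{X_k}\lesssim\|w(t_0)\|+\|F\|_{X_k'}.
\end{equation}
For $k=0$ this is the energy estimate for the heat equation. Let $k\ne0$.

\textbf{Step 1: a steady profile $U=b$.} The operator $ikL_k-\nu\Delta_k$ is sectorial with compact resolvent. By \eqref{lap}, its spectrum lies in the open right half plane, so its semigroup decays exponentially. By \eqref{lap} and Plancherel's theorem in time, the solution operator maps $L^2Y_k^*$ to $L^2Y_k$ with norm $O(1)$. The same then holds for the backward adjoint problem. We have the energy inequality
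\[
\frac12\frac d{dt}\|w\|^2\le C\|w\|_{Y_k}^2+|\la F,w\ra|,
\]
and its analogue for the adjoint. Thus both solution operators map $L^2Y_k^*$ to $C_tL^2$. By duality, initial data in $L^2$ and forces in $L^1L^2$ produce solutions in $L^2Y_k$. One more use of the energy inequality gives \eqref{lin0}.

Since $\|\nu\Delta_kw\|_{Y_k^*}+\|kb''\Delta_k^{-1}w\|_{Y_k^*}\lesssim\|w\|_{Y_k}$, the same bound holds for $\|w\|_{Z_k}$. Using \eqref{wed} with $\theta=0$ and $\tau=1$, we obtain
\begin{equation}\label{frozen}
\mathcal D(w):=\|w\|_{X_k}+(\nu k^2)^{1/6}\|b'w\|_{L^2L^2}\lesssim\|w(t_0)\|+\|F\|_{X'_k}.
\end{equation}

\textbf{Step 2: intervals of length at most $\ell=\Lambda(\nu|k|)^{-1/2}$.} Here $\Lambda$ is a large constant. Let $b=U(t_0)$ and $h=\nu/|k|$. The two critical values of $b$ are separated, so we can write
\[
U(t,y)=\alpha(t)+(1+\beta(t))b(y)+V(t,y),
\]
where $V$ vanishes at both critical points of $b$. By \eqref{hypU},
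\[
|\beta|+\|V\|_{C^3}\lesssim\nu\ell=\Lambda h^{1/2},\qquad|V|\lesssim\Lambda h^{1/2}|b'| .
\]
Multiply $w$ and $F$ by $\exp(ik\int_{t_0}^t\alpha)$, and change time by $dt'=(1+\beta)dt$. This changes the norms by bounded factors. The equation becomes
\[
(\p_{t'}+ikL_k-\nu\Delta_k)w=(1+\beta)^{-1}\big(F-ikVw+ikV''\Delta_k^{-1}w-\beta\nu\Delta_kw\big).
\]
The last two terms are $O(\Lambda h^{1/2}\|w\|_{X_k})$ in $L^2Y_k^*$. By \eqref{Y},
\[
\|kVw\|_{L^2Y_k^*}\lesssim(\nu|k|)^{-1/4}|k|\Lambda h^{1/2}\|b'w\|_{L^2L^2}\le\Lambda h^{1/12}\mathcal D(w).
\]
If $\nu$ is small depending on $\Lambda$, these terms are absorbed in \eqref{frozen}. Thus \eqref{lin0} holds on such intervals, with a constant independent of $\Lambda$.

\textbf{Step 3: long intervals.} If $F=0$, then Step 2 and \eqref{Y} give
\[
\ell\|w(t_0+\ell)\|^2\lesssim\int_{t_0}^{t_0+\ell}\|w\|^2dt\lesssim(\nu|k|)^{-1/2}\|w(t_0)\|^2 .
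\]
Fix $\Lambda$ so that $\|w(t_0+\ell)\|\le\frac12\|w(t_0)\|$. Divide $J$ into consecutive intervals $J_n$ of length $\ell$, the last possibly shorter. For general $F$, let $A_n$ be the norm of $w$ at the left endpoint of $J_n$. Then
\[
A_{n+1}\le\tfrac12A_n+C\|F\|_{X_k'(J_n)},\qquad\|w\|_{X_k(J_n)}\lesssim A_n+\|F\|_{X_k'(J_n)}.
\]
Since $\sum_n\|F\|^2_{X_k'(J_n)}\lesssim\|F\|^2_{X_k'(J)}$, summing in $\ell^2$ proves \eqref{lin0}.

\textbf{Step 4: duality.} For $H\in X_k'$, let $z$ solve the adjoint equation
\begin{equation}\label{adj}
-(\p_t+ikU)z+ik\Delta_k^{-1}(U''z)-\nu\Delta_kz=H,\qquad z(t_1)=0 .
\end{equation}
If $k=0$, the nonlocal term is absent, and it suffices to take $H$ with mean zero. The dual of \eqref{lin0} is $\|z\|_{X_k}\lesssim\|H\|_{X_k'}$. Equation \eqref{adj} then gives $\|z\|_{Z_k}\lesssim\|H\|_{X_k'}$. Now \eqref{lin} follows from
\[
\int_J\la w,H\ra\,dt=\la w(t_0),z(t_0)\ra+\int_J\la F,z\ra\,dt .
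\]
Finally, let $z$ solve the adjoint equation with $H=0$ and data at a time $t_2\in J$. Then $\|z(t)\|\lesssim\|z(t_2)\|$ for $t\le t_2$. Differentiating in $y$ shows that $\|(\p_t+ikU+\nu\Delta_k)z'\|\lesssim|k|\|z\|$. The energy estimate gives $\|z(t)\|_\Hp\lesssim\la t_2-t\ra\|z(t_2)\|_\Hp$, and \eqref{linH} follows by duality.
\end{proof}

\section{Bounds on the approximate solution}\label{sec:app}
From now on $b$, $U$ and $\ep$ are as in Theorem \ref{thm1}, and $\K$ is the closure appearing there. For small $\nu$, \eqref{hypU} holds on $[0,S/\nu)$. Set
\[
T_0=\nu^{-2/9},\qquad T_1=\nu^{-1/2},\qquad s=\nu^{1/3}t,\qquad\rho=(1+s)^{-3/2},\qquad q=\jt^{-2}(s+s^{3/2}).
\]
The number $\rho$ is the width of the layer around the critical points in which vorticity survives at time $t$. In this section $0\le t\le T_1$. Then
\begin{equation}\label{elem}
\jt^{-1}\lesssim\rho^2,\qquad q\lesssim\min\big(\jt^{-3/2},\nu^{1/3}\big),\qquad\|q\|_{L^2(0,T_1)}\lesssim\nu^{1/3}+\nu^{1/2}|\log\nu|^{1/2}\lesssim\nu^{1/3}.
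\end{equation}
Let $\theta(t,y)=\int_0^t(U-b)\,dt'$. By \eqref{defU} and \eqref{small},
\begin{equation}\label{theta}
\|U-b\|_{C^2}\lesssim\nu^{1/3},\qquad\|\theta\|_{C^2}\lesssim s .
\end{equation}
Apply Theorem \ref{thm:BCJ} with $\omega^E(0)=P_{\ne}\omega_{\rm in}$. By Cauchy--Schwarz, $\sum_kk^2\ep_k\lesssim\ep$. Define $\omega^a_0=0$ and, for $k\ne0$,
\begin{equation}\label{ansatz}
\omega^a_k:=m_k\omega_k^E=e^{-iktb}f_km_k,\qquad m_k:=\exp\big(-ik\theta-\nu k^2|b'|^2t^3/3\big).
\end{equation}
Let $\psi^a=\Delta^{-1}\omega^a$, $u^a=\nabla^\perp\psi^a$, and $\psi^c_k=\psi_k^a-m_k\psi_k^E$. We use the weight $\G=\exp(-|b'|^2/(48\rho^2))$. It satisfies $|b'|^n\G\lesssim_n\rho^n$ and $\|\G\|_{L^p}\lesssim\rho^{1/p}$.

\begin{lemma}\label{lem:app}
For $0\le t\le T_1$,
\begin{gather}
|\omega_k^a|\lesssim\ep_k\big(|b'|^2+\jt^{-1}\big)|m_k|\lesssim\ep_k\rho^2\G,\qquad|\Gamma\omega^a_k|\lesssim|k|\ep_k\rho\G,\label{aom}\\
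|k\psi_k^c|+|\p_y\psi_k^c|\lesssim\ep_kq,\qquad|k\psi_k^a|\lesssim\ep_k\big(\jt^{-2}+q\big),\label{apsi}\\
|\p_y\psi_k^a|\lesssim\ep_k\big(\jt^{-3/2}+\jt^{-1}|b'|\big),\qquad|\Gamma\psi_k^a|\lesssim\ep_k\big(\jt^{-3/2}+tq\big).\label{apsi2}
\end{gather}
\end{lemma}

\begin{proof}
Since $s^3\ge\rho^{-2}/4-1$, we have $|m_k|^{1/2}\lesssim\G^2$. Differentiating \eqref{ansatz} and using \eqref{theta} gives
\begin{equation}\label{m}
|m_k'|\lesssim|k|(s+s^{3/2})\G^2\lesssim|k|\rho^{-1}\G^2,\qquad|m_k''|\lesssim k^2(s+s^3)\G^2\lesssim k^2\rho^{-2}\G^2 .
\end{equation}
With \eqref{Ef} and \eqref{elem}, this proves \eqref{aom}. Next,
\[
\Delta_k\psi_k^c=m_k''\psi_k^E-2\p_y(m_k'\psi_k^E).
\]
The kernels of $k\Delta_k^{-1}$ and $\p_y\Delta_k^{-1}$ are $O(e^{-|k||y-z|})$, and $\p_y^2\Delta_k^{-1}=1+k^2\Delta_k^{-1}$. Hence
\[
|k\psi_k^c|+|\p_y\psi_k^c|\lesssim\big(\|m_k''\|_{L^1}+\|m_k'\|_{L^\infty}\big)\|\psi_k^E\|_{L^\infty}\lesssim\ep_kq .
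\]
By \eqref{Epsi}, \eqref{m} and \eqref{elem}, we also have $|\Gamma(m_k\psi_k^E)|\lesssim\ep_k\jt^{-3/2}$. The remaining bounds follow from $\psi_k^a=m_k\psi^E_k+\psi_k^c$ and $\p_y=\Gamma-iktb'$.
\end{proof}

\begin{lemma}\label{lem:res}
We have $\p_t\omega^a+\cL_U\omega^a+u^a\cdot\nabla\omega^a=\cR_1+\cR_2$, where $P_0\cR_2=0$ and, on $[0,T_1]$,
\[
\|\cR_1\|_{L^1L^2}+\|\cR_2\|_{L^2H^1}\lesssim\ep\nu^{1/3}.
\]
\end{lemma}

\begin{proof}
Write $g_k=f_km_k$. The term $\nu k^2t^2|b'|^2\omega_k^a$ coming from the Laplacian cancels against $\p_tm_k$, and we obtain
\begin{align*}
(\p_t\omega^a+\cL_U\omega^a)_k={}&-ikU''\psi_k^c+ik(b''-U'')m_k\psi^E_k\\
&-\nu e^{-iktb}\big(g_k''-k^2g_k-2iktb'g_k'-iktb''g_k\big).
\end{align*}
Take $\cR_2=-U''\p_x\psi^c$. Its bound follows from \eqref{apsi} and \eqref{elem}. The second term is $O(\ep_k\nu^{1/3}\jt^{-2})$. By \eqref{Ef}, \eqref{aom} and \eqref{m}, the last term has $L^2$ norm $O(\nu k^2\ep_k(1+t\rho^{5/2}))$, and
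\[
\nu\int_0^{T_1}(1+t\rho^{5/2})\,dt\le\nu^{1/2}+\nu^{1/3}\int_0^\infty s(1+s)^{-15/4}ds\lesssim\nu^{1/3}.
\]
Finally, $u^a\cdot\nabla\omega^a=\p_x\psi^a\,\Gamma\omega^a-\Gamma\psi^a\,\p_x\omega^a$. By Lemma \ref{lem:app} this is $O(\ep^2(\jt^{-3/2}+tq\rho^2))$. Since $\int tq\rho^2dt\le\int(1+s^{1/2})(1+s)^{-3}ds$, its norm in $L^1L^2$ is $O(\ep^2)=O(\ep\nu^{1/3})$.
\end{proof}

\section{Proof of Main Results}\label{sec:proof}
Let $w=\omega-\omega^a$, $\phi=\Delta^{-1}w$ and $u^w=\nabla^\perp\phi$. Then $w$ has mean zero, $w(0)=0$, and
\begin{equation}\label{weq}
\p_tw+\cL_Uw=-u^w\cdot\nabla w-u^a\cdot\nabla w-u^w\cdot\nabla\omega^a-\cR_1-\cR_2 .
\end{equation}

\subsection{Bounds on the interaction terms}
The two lemmas of this subsection hold for arbitrary functions with mean zero.

\begin{lemma}\label{lem:bil}
On any time interval, $\|\nabla^\perp\Delta^{-1}w\cdot\nabla\tilde w\|_{X'}\lesssim\nu^{-2/3}\|w\|_X\|\tilde w\|_X$.
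\end{lemma}

\begin{proof}
For $k\ne0$ we have $\|u^w_k\|_{L^\infty}^2\lesssim\|w_k\|_\Hm\|w_k\|$. By \eqref{Y},
\[
\|u^w_k\|_{L^2L^\infty}\lesssim(|k|\gamma_k)^{-1/4}\|w_k\|_{X_k}.
\]
Splitting the sum at $|k|=\nu^{-1/3}$ gives $\sum_{k\neq0}(|k|\gamma_k)^{-1/2}\lesssim\nu^{-1/3}$. Hence
\[
\|P_{\ne}u^w\cdot\nabla\tilde w\|_{L^1L^2}\le\|P_{\neq}u^w\|_{L^2L^\infty}\|\nabla\tilde w\|_{L^2L^2}\lesssim\nu^{-1/6}\nu^{-1/2}\|w\|_X\|\tilde w\|_X .
\]
The zero mode contributes $-ik\phi_0'\tilde w_k$. Its norm in $L^2Y_k^*$ is $O(|k|\gamma_k^{-1}\|w\|_X\|\tilde w_k\|_{X_k})$, and $|k|\gamma_k^{-1}\le\nu^{-2/3}$.
\end{proof}

\begin{lemma}\label{lem:react}
On any interval $J\subset[T_0,T_1]$,
\[
\|u^a\cdot\nabla w\|_{Z^*}+\|u^w\cdot\nabla\omega^a\|_{Z^*}\lesssim\ep\nu^{-1/3}\|w\|_X .
\]
\end{lemma}

\begin{proof}
By \eqref{theta}, Lemma \ref{lem:avg} applies with $\tau=1+s$. Some terms will be bounded in $L^1L^2$. The others will be paired with $z\in Z$ and expanded in modes. We write $l$ for the mode of the approximate solution, $j$ for that of $w$, and $k=j+l$ for that of $z$. By Young's inequality, it is enough to bound each such pairing by a constant times
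\begin{equation}\label{goal}
|l|\ep_l\,\nu^{-1/3}\|w_j\|_{X_j}\|z_k\|_{Z_k}.
\end{equation}

\textbf{Step 1: transport.} By Lemma \ref{lem:app},
\[
|(u^a\cdot\nabla w)_k|\lesssim\sum_{j+l=k}\ep_l\big(t^{-3/2}|(\nabla w)_j|+t^{-1}|b'||jw_j|\big).
\]
The first part is acceptable, because $\|t^{-3/2}\|_{L^2(J)}\,\nu^{-1/2}\lesssim\nu^{-5/18}$. In the second part $j\ne0$. If $k\neq0$, we use $\tau/t\lesssim T_0^{-1}$, \eqref{Y} and \eqref{wed} to get
\[
\int_J\!\int t^{-1}|b'||jw_j||z_k|\lesssim\nu^{2/9}\cdot\nu^{-7/18}|j|^{1/3}\|w_j\|_{X_j}\cdot\nu^{-1/6}|k|^{-1/3}\|z_k\|_{Z_k}.
\]
The powers of $\nu$ add up to $-1/3$, and $|j|\lesssim|k||l|$. This gives \eqref{goal}. If $k=0$, then $j=-l$, and the integral is at most
\[
|l|\,\|t^{-1}\|_{L^2(J)}\|w_j\|_{L^2L^2}\|z_0\|_{L^\infty L^2}\lesssim|l|\nu^{-1/4}\|w_j\|_{X_j}\|z_0\|_{Z_0}.
\]

\textbf{Step 2: lower order reaction terms.} Write
\[
u^w\cdot\nabla\omega^a=\p_x\phi\,\Gamma\omega^a-\p_y\phi\,\p_x\omega^a-tb'\,\p_x\phi\,\p_x\omega^a .
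\]
We have $\|\nabla P_{\ne}\phi\|_{L^2L^2}+\|\phi_0'\|_{L^\infty L^\infty}\lesssim\|w\|_X$. By \eqref{aom}, the first two terms are bounded in $L^1L^2$ by
\[
C\ep\big(\|\rho\|_{L^2_t}+\|\rho^{5/2}\|_{L^1_t}\big)\|w\|_X\lesssim\ep\nu^{-1/3}\|w\|_X .
\]
In the last term we insert $1=\sum_\alpha\chi_\alpha^2$. Let $r_0=\nu^{1/9}=T_0^{-1/2}$. The pieces with $r_\alpha<r_0$ are supported where $|b'|\lesssim r_0$. There \eqref{aom} gives
\[
|tb'\p_x\omega^a|\lesssim\ep\big(t|b'|^3+|b'|\big)\G\lesssim\ep\big(r_0^{3/2}t\rho^{3/2}+\rho\big).
\]
Since $\|t\rho^{3/2}\|_{L^2_t}\lesssim\nu^{-1/2}$, the right side is $O(\ep\nu^{-1/3})$ in $L^2_t$. So the sum of these pieces is also acceptable in $L^1L^2$.

\textbf{Step 3: echoes.} Fix $\alpha$ with $r=r_\alpha\ge r_0$, and let $\Theta=\tau+r^{-1}$. For $j,l\ne0$ we must bound
\[
\mathcal I_\alpha:=|jl|\,\Big|\int_J\!\int\chi_\alpha^2\,e^{-iltb}\,g\,\overline{e^{ik\theta}z_k}\,dy\,dt\Big|,\qquad g:=t\,b'f_l\,|m_l|\,e^{ij\theta}\phi_j .
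\]
On $J$ we have $t^{-1}\le r^2$. So \eqref{Ef} gives $|b'f_l|+r|(b'f_l)'|\lesssim\ep_lr^3$ on $I_\alpha$. On the same interval, $|m_l|+r\big|\p_y|m_l|\big|\lesssim e^{-cr^2s^3}$ for some $c>0$. Therefore
\[
\|g'\|_{L^2(I_\alpha)}+r^{-1}\|g\|_{L^2(I_\alpha)}\lesssim\ep_l\,tr^3e^{-cr^2s^3}\,\Theta\,\|\phi_j\|_{H_j^1}.
\]
Apply \eqref{Mpair} with $N=r^{-1}$ and $\xi=lrt$, then Cauchy--Schwarz in time, and then \eqref{avg}. Since $k-l=j$, this gives
\[
\mathcal I_\alpha\lesssim|l|\ep_l\,\sup_t\big(tr^3e^{-cr^2s^3}\Theta^{3/2}\big)\;|j|^{1/2}\|\phi_j\|_{L^2H^1_j}\,\|z_k\|_{Z_k}.
\]
Here $|j|^{1/2}\|\phi_j\|_{L^2H_j^1}\le\|w_j\|_{X_j}$. Put $s=r^{-2/3}\varsigma$. Then $\Theta\le(2+\varsigma)/r$, so the supremum is at most
\[
\nu^{-1/3}r^{3-\frac23-\frac32}\sup_{\varsigma\ge0}\varsigma(2+\varsigma)^{3/2}e^{-c\varsigma^3}\lesssim\nu^{-1/3}r^{5/6}.
\]
Summing over $\alpha$ gives \eqref{goal}.
\end{proof}

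\subsection{The interval $[0,T_0]$}
For $T\le T_0$ define, with norms over $[0,T]$,
\[
E=\|w\|_{L^\infty L^2}+\nu^{1/2}\|\nabla w\|_{L^2L^2},\qquad D=\|\nabla P_{\ne}\phi\|_{L^2L^2}.
\]
We have $|\nabla\omega^a|\lesssim\ep\jt$ and $|\p_x\omega^a|\lesssim\ep$. Since $\ep T_0^{3/2}\le c_0$, it follows that
\begin{equation}\label{r0}
\|u^w\cdot\nabla\omega^a\|_{L^1L^2}\lesssim\ep T_0^{3/2}D+\ep T_0E\lesssim c_0(D+E).
\end{equation}
Pair \eqref{weq} with $w$. The two transport terms vanish, and $\la U''\p_x\phi,w\ra=-\la U'''\p_x\phi,\p_yP_{\neq}\phi\ra$. By Lemma \ref{lem:res} and \eqref{r0},
\[
E^2\lesssim D^2+c_0(D+E)E+\ep\nu^{1/3}(D+E).
\]
For small $c_0$ this gives $E\lesssim D+\ep\nu^{1/3}$.

To bound $D$, we use linearity and treat separately the solution generated by each term on the right of \eqref{weq}. We write the transport terms in divergence form.
\begin{itemize}
\item By \eqref{lin}, the terms $\cR_1$, $\cR_2$ and $u^w\cdot\nabla\omega^a$ contribute $O(\ep\nu^{1/3}+c_0(D+E))$.
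\item By \eqref{lin} and \eqref{Y}, a force $ikg_k$ contributes at most $C|k|^{1/2}\gamma_k^{-1/2}\|g_k\|_{L^2L^2}$ to $\|w_k\|_{L^2\Hm}$. So $\p_x(u^{a,x}w)$ contributes at most
\[
C\nu^{-1/3}\|u^{a,x}\|_{L^2L^\infty}E\lesssim c_0E .
\]
\item By \eqref{linH}, the term $\p_y(u^{a,y}w)$ contributes at most $CT_0^{3/2}\|u^{a,y}\|_{L^1L^\infty}E\lesssim c_0E$.
\item The inequality $\|u^w\|_{L^\infty}\lesssim\|w\|^{6/7}\|\nabla w\|^{1/7}$ gives
\[
\|u^w\|_{L^2L^\infty}\lesssim T_0^{3/7}\nu^{-1/14}E=\nu^{-1/6}E .
\]
So $\nabla\cdot(u^ww)$ contributes $O(\nu^{-2/3}E^2)$, by \eqref{lin} and \eqref{Y}.
\end{itemize}
For small $c_0$ we conclude that $E\lesssim\ep\nu^{1/3}+\nu^{-2/3}E^2$. Now $E$ is continuous in $T$ and vanishes at $T=0$, and $\ep\nu^{1/3}\le c_0\nu^{2/3}$. Therefore
\begin{equation}\label{stage1}
\sup_{t\le T_0}\|w(t)\|\lesssim\ep\nu^{1/3}.
\end{equation}

\subsection{The interval $[T_0,T_1]$}
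Apply \eqref{lin} to \eqref{weq} on $[T_0,T]$, where $T\le T_1$. By \eqref{stage1} and Lemmas \ref{lem:res}, \ref{lem:bil} and \ref{lem:react},
\[
\|w\|_X\lesssim\ep\nu^{1/3}+c_0\|w\|_X+\nu^{-2/3}\|w\|_X^2 .
\]
Continuity in $T$ gives $\|w\|_X\lesssim\ep\nu^{1/3}$ if $c_0$ is small. Thus
\begin{equation}\label{stage2}
\sup_{t\le T_1}\|w(t)\|\lesssim\ep\nu^{1/3}.
\end{equation}
Together with \eqref{aom}, this proves part (iii) of Theorem \ref{thm1}. We also have $P_0\omega^a=0$ and $\|\omega^a\|\lesssim\ep\rho^{5/2}\approx\ep\la\nu t^3\ra^{-5/4}$. With \eqref{apsi}, \eqref{apsi2} and \eqref{elem}, this gives (i) and (ii) for $t\le T_1$. In particular,
\begin{equation}\label{T1}
\|\omega(T_1)\|\lesssim\ep\nu^{1/3}\le c_0\nu^{2/3}.
\end{equation}

\subsection{Proof of Theorem \ref{thm1} for $t\ge T_1$}
The approximate solution is no longer needed.

\begin{proposition}\label{prop:L2}
Assume \eqref{hypU} on $[t_0,t_1]$, with $\nu$ small. There are $c_1,c>0$, depending only on $\K$, $C_0$ and $\kappa$, with the following property. If $\omega$ has mean zero, solves the equation in \eqref{main}, and $\|\omega(t_0)\|\le c_1\nu^{2/3}$, then on $[t_0,t_1]$
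\begin{gather*}
\|P_{\ne}\omega(t)\|\lesssim e^{-c\nu^{1/2}(t-t_0)}\|P_{\ne}\omega(t_0)\|,\\
\|P_0\omega(t)-e^{\nu(t-t_0)\p_y^2}P_0\omega(t_0)\|\lesssim\|P_{\ne}\omega(t_0)\| .
\end{gather*}
\end{proposition}

\begin{proof}
By \eqref{lin}, Lemma \ref{lem:bil} and continuity, $\|\omega\|_X\lesssim c_1\nu^{2/3}$. Write
\[
u\cdot\nabla\omega=P_{\ne}u\cdot\nabla\omega+P_0u\cdot\nabla P_{\ne}\omega .
\]
Then Lemma \ref{lem:bil} gives $\|u\cdot\nabla\omega\|_{X'}\lesssim c_1\|P_{\ne}\omega\|_X$ on every subinterval. For small $c_1$, \eqref{lin} now implies $\|P_{\ne}\omega\|_{X([t,t_1])}\lesssim\|P_{\ne}\omega(t)\|$ for each $t$. In particular,
\[
\sup_{[t,t_1]}\|P_{\ne}\omega\|^2+\nu^{1/2}\int_t^{t_1}\|P_{\neq}\omega\|^2\lesssim\|P_{\ne}\omega(t)\|^2 .
\]
So $\|P_{\ne}\omega\|$ is halved in time $C\nu^{-1/2}$, which gives the first bound. The second follows from \eqref{lin} with $k=0$.
\end{proof}

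By \eqref{T1}, Proposition \ref{prop:L2} applies on $[T_1,t_1]$ for every $t_1<S/\nu$. This completes the proof of Theorem \ref{thm1}. If $S=\infty$, applying it with larger and larger $t_0$ also shows that $\|\omega(t)\|\to0$. \qed

\subsection{Proof of Theorem \ref{thm2}}
The function $b'$ changes sign exactly twice. Choose $y_0$ and $a$ so that $\cos(y-y_0)-a$ changes sign at the same two points. Then $\int b'\cos(y-y_0)\,dy\ne0$. Hence $e^\sigma B(\sigma)$ converges, as $\sigma\to\infty$, to a nonzero multiple of a translate of $\cos y$. This limit is admissible since $\kappa<1$, see \cite{WZZ20,BCJ24}. Admissibility is preserved under multiplication by positive constants. So the closure $\K'$ of
\[
\{e^nB(\sigma):n\in\mathbb N,\ n\le\sigma\le n+1\}
\]
is a compact set of admissible profiles.

On $[n/\nu,(n+1)/\nu]$, multiply $U$ and $\omega$ by $e^n$ and time by $e^{-n}$. We obtain the equation in \eqref{main} with viscosity $\nu_n=e^n\nu$, on an interval of length $\nu_n^{-1}$. For small $\nu$, \eqref{hypU} holds there with $\K'$ and $\nu_n$, uniformly in $n$. Set
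\[
a_n=e^n\|P_0\omega(n/\nu)\|,\qquad d_n=e^n\|P_{\ne}\omega(n/\nu)\| .
\]
Theorem \ref{thm1} with $S=2$ gives $a_1+d_1\lesssim\ep\nu^{1/3}$. Let $\nu_*>0$ be a small constant depending on $\K'$. As long as $\nu_n\le\nu_*$ and $a_n+d_n\le c_1\nu_n^{2/3}$, Proposition \ref{prop:L2} gives
\[
d_{n+1}\le Ce^{-c\nu_n^{-1/2}}d_n\le\tfrac12d_n,\qquad a_{n+1}\le a_n+Cd_n .
\]
By induction $a_n+d_n\lesssim\ep\nu^{1/3}$, so the smallness condition persists if $c_0$ is small. This proves the theorem up to time $n_*/\nu$, where $n_*$ is the first $n$ with $\nu_n>\nu_*$.

For later times, the energy identity and Poincar\'e's inequality give
\[
\frac12\frac d{dt}\|\omega\|^2\le\big(C\|U''\|_{L^\infty}-\nu\big)\|\omega\|^2,\qquad\int_{n_*/\nu}^\infty\|U''\|_{L^\infty}dt\lesssim\frac{e^{-n_*}}\nu\le\frac1{\nu_*}.
\]
Gronwall's inequality finishes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BW13} M. Beck and C. E. Wayne, \emph{Metastability and rapid convergence to quasi-stationary bar states for the two-dimensional Navier--Stokes equations}, Proc. Roy. Soc. Edinburgh Sect. A 143 (2013).

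\bibitem{BVW18} J. Bedrossian, V. Vicol and F. Wang, \emph{The Sobolev stability threshold for 2D shear flows near Couette}, J. Nonlinear Sci. 28 (2018).

\bibitem{BCJ24} R. Beekie, S. Chen and H. Jia, \emph{Uniform vorticity depletion and inviscid damping for periodic shear flows in the high Reynolds number regime}, arXiv:2403.13104.

\bibitem{BCJ26} R. Beekie, S. Chen and H. Jia, \emph{Optimal linear inviscid damping and vorticity depletion for non-monotonic shear flows}, arXiv:2610.08912.

\bibitem{BH24} R. Beekie and S. He, \emph{Transition threshold for strictly monotone shear flows in Sobolev spaces}, arXiv:2409.09219.

\bibitem{BM10} F. Bouchet and H. Morita, \emph{Large time behavior and asymptotic stability of the 2D Euler and linearized Euler equations}, Phys. D 239 (2010).

\bibitem{CJWZ25} Q. Chen, H. Jia, D. Wei and Z. Zhang, \emph{Asymptotic stability of the Kolmogorov flow at high Reynolds numbers}, arXiv:2510.13181.

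\bibitem{CLSZ25} Q. Chen, H. Li, S. Shen and Z. Zhang, \emph{Asymptotic stability of the symmetric flow via inviscid damping and enhanced dissipation}, preprint (2025).

\bibitem{CEW20} M. Coti Zelati, T. M. Elgindi and K. Widmayer, \emph{Enhanced dissipation in the Navier--Stokes equations near the Poiseuille flow}, Comm. Math. Phys. 378 (2020).

\bibitem{IIJ24} A. D. Ionescu, S. Iyer and H. Jia, \emph{Linear inviscid damping and vorticity depletion for non-monotonic shear flows}, Ars Inven. Anal. (2024).

\bibitem{LZ} H. Li and W. Zhao, \emph{Viscosity driven instability of shear flows without boundaries}, preprint (2024).

\bibitem{MZ22} N. Masmoudi and W. Zhao, \emph{Stability threshold of two-dimensional Couette flow in Sobolev spaces}, Ann. Inst. H. Poincar\'e C 39 (2022).

\bibitem{WZ23} D. Wei and Z. Zhang, \emph{Nonlinear enhanced dissipation and inviscid damping for the 2D Couette flow}, Tunis. J. Math. 5 (2023).

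\bibitem{WZ} D. Wei and Z. Zhang, \emph{Asymptotic stability threshold of the 2D Couette flow in a finite channel}, preprint.

\bibitem{WZZ19} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping and vorticity depletion for shear flows}, Ann. PDE 5 (2019).

\bibitem{WZZ20} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping and enhanced dissipation for the Kolmogorov flow}, Adv. Math. 362 (2020).

\bibitem{YMC03} Z. Yin, D. C. Montgomery and H. J. H. Clercx, \emph{Alternative statistical-mechanical descriptions of decaying two-dimensional turbulence in terms of ``patches'' and ``points''}, Phys. Fluids 15 (2003).

\bibitem{Z26} N. Zhang, \emph{Nonlinear stability of two-dimensional Poiseuille flow via a dilation multiplier}, arXiv:2611.28750.

\end{thebibliography}

\end{document}
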